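\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}

\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\p}{\partial}
\renewcommand{\epsilon}{\varepsilon}
\DeclareMathOperator{\interior}{int}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title{Finitely many tears in planar optimal transport}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{35J96, 49Q22, 35R35}

\begin{abstract}
We determine the structure of the singular set for quadratic optimal transport in the plane when the densities and the boundary of the target are real-analytic. With no convexity, connectedness or separation assumed of the target, this set is a locally finite graph, and a finite one if the source is convex. Its edges are analytic arcs, and the optimal map continues analytically across each edge from either side. The proof constructs a Schwarz reflection: an orientation reversing branched map which fixes the singular set, and must ramify wherever three tears meet. An example with infinitely many tears shows that analyticity cannot be weakened to $C^\infty$ smoothness.
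\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

When the target of an optimal transport problem is not convex, the optimal map may be discontinuous even for constant densities \cite{Ca}. The source is then cut along \emph{tears}, whose two sides go to different parts of the boundary of the target. A basic problem is to describe the closure $\Sigma$ of this set of discontinuities. Much is known about its size. It has zero volume, by work of Figalli and Kim \cite{FK} and De Philippis and Figalli \cite{DF}. For smooth data and quadratic cost, Chen, Li, Li, Liu and Wu \cite{CLLLW} recently showed that its dimension is at most $n-1$.

Detailed descriptions of its shape have required the target to be built from separated, convex or flat pieces. Kitagawa and McCann \cite{KM} showed that tears between separated pieces are graphs of differences of convex functions, and are $C^{1,\alpha}$ under further convexity hypotheses. Chen and Liu \cite{CL} obtained higher regularity for two convex pieces. For polygonal targets, Chen, Li and Liu \cite{CLL} proved that $\Sigma$ is a smooth curve away from finitely many points, and McCann and Rakshit \cite{MR} bounded its length. A curved target is different, because a tear may originate at any point of a concave boundary arc. Here the planar theorems of Yu \cite{Yu} and Figalli \cite{Fi} describe the discontinuities, under mild hypotheses, as $C^1$ curves away from a countable set. They leave open whether these curves are finite in number, whether they can branch or end infinitely often, and whether they are smoother than $C^1$.

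We answer these questions for analytic data in the plane. Our main result, Theorem \ref{thm: main}, asserts that $\Sigma$ is a locally finite graph with real-analytic edges, for an arbitrary source domain and an arbitrary target with analytic boundary. The graph is finite if the source is convex. The subdifferential at each vertex is identified as well. This is a counterpart of the theorems of Myers \cite{My} on the cut locus of an analytic surface and of Sakai \cite{Sa} on planar free boundaries. It also complements the recent work of Rakshit and Sen \cite{RS}, who realize a prescribed analytic graph as a tear. Our arguments are specific to two dimensions. For nonconvex sources they do not exclude vertices accumulating at the boundary of the source.

The core of the proof is a substitute for the Schwarz function in Sakai's theory. Near a concave arc of the target's boundary, there is for each point $a$ an exact solution of the transport equation which collapses the whole arc onto $a$. Given a point $x$ of the source, let $S(x)$ be the apex $a$ of the unique such solution which sends $x$ to the same place as the optimal map does. Although the optimal map jumps, $S$ is continuous and fixes each point of $\Sigma$. Ellipticity makes $S$ reverse orientation. An orientation reversing homeomorphism cannot fix three arcs with a common endpoint, so every junction of $\Sigma$ is a branch point of $S$. But branch points are isolated.

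Several ingredients have precedents. The conical solutions are those which G\'alvez, Jim\'enez and Mira \cite{GJM} obtained from a Cauchy problem in classifying isolated singularities. Comparison with a family of exact solutions goes back to Hopf and was developed by G\'alvez and Mira \cite{GM}. The degree argument in Section \ref{sec: reflections} is that of Titus and Young \cite{TY}. The final passage from smoothness to analyticity follows Kinderlehrer, Nirenberg and Spruck \cite{KNS}.

The paper is arranged as follows. Section \ref{sec: reflections} proves a topological theorem on fixed sets of reflections. Section \ref{sec: OT} states the main theorem and collects background. Section \ref{sec: chords} shows that tears cannot originate where the curvature of the target vanishes. Section \ref{sec: Schwarz} constructs $S$, and Section \ref{sec: structure} deduces that $\Sigma$ is a graph. Section \ref{sec: analytic} proves that its edges are analytic. An appendix gives a $C^\infty$ example with infinitely many tears.

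We identify $\R^2$ with $\C$ when convenient. Numerical subscripts on points denote coordinates, and $e_1,e_2$ is the standard basis. The letter $C$ denotes a positive constant which may change from line to line. A \emph{finite graph} is a finite union of points and arcs, any two of the arcs meeting only at endpoints.

\section{Fixed sets of reflections}\label{sec: reflections}

\begin{defin}[Reversing maps]
A continuous map from an open subset of $\R^2$ to $\R^2$ is \emph{reversing} if it is open, its fibres are discrete, and its local degree is negative at every point.
\end{defin}

Sto\"ilow's theorem \cite{St} states that a continuous open planar map with totally disconnected fibres is a homeomorphism followed by a holomorphic function. Near each point, a reversing map is therefore topologically equivalent to $z\mapsto\bar z^k$ for some $k\ge1$. The \emph{branch points}, where $k\ge2$, do not accumulate in its domain.

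\begin{thm}[Fixed sets are graphs]\label{thm: fixed}
Let $D$ be an open disc, $E\subset D$ relatively closed and nowhere dense, and $S:D\to\R^2$ continuous. Suppose $S$ fixes every point of $E$ and is reversing on $D\setminus E$. Then:
\begin{enumerate}[(i)]
\item $S$ is reversing on $D$.
\item If $S$ has local degree $-k$ at $x$, any family of arcs in $E$ which issue from $x$ and are otherwise disjoint has at most $k+1$ members.
\item Every subset of $E$ which is a finite union of continuous images of $[0,1]$ is a finite graph.
\end{enumerate}
\end{thm}

\begin{proof}
(i) Each fibre of $S$ has at most one point in $E$ and is discrete in $D\setminus E$, so it is countable. Given $x\in D$, there are thus arbitrarily small discs $U$ centred at $x$ with $S(x)\notin S(\p U)$. Let $U'$ be the component of $\R^2\setminus S(\p U)$ containing $S(x)$. The open set $U\cap S^{-1}(U')$ meets $D\setminus E$, where $S$ is open, so its image contains a point $z\in U'\setminus E$. The preimages of $z$ in $U$ lie outside $E$. They are finite in number and have negative local degree. Hence $\deg(S,U,\cdot)$ is negative at $z$, and so throughout $U'$. Thus $U'\subset S(U)$, and $S$ is open. Sto\"ilow's theorem now gives (i).

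(ii) Suppose there are $m\ge2$ such arcs. Let $B$ be a small disc centred at $x=S(x)$, and $U$ the component of $S^{-1}(B)$ containing $x$. Then $U$ is a Jordan domain and $S:\p U\to\p B$ is an orientation reversing $k$-fold covering. Stop each arc at its first point $a_i$ on $\p B$. Being fixed by $S$, the arc stays in $U$ until it reaches $a_i\in\p U$. The cyclic order of the $a_i$ is therefore the same on $\p U$ as on $\p B$, namely that of the arcs around $x$. Number the $a_i$ counterclockwise, and let $\theta_i$ be the angle from $a_i$ to $a_{i+1}$ on $\p B$. As a point runs counterclockwise along $\p U$ from $a_i$ to $a_{i+1}$, its image runs clockwise from $a_i$ to $a_{i+1}$, through an angle of at least $2\pi-\theta_i$. Summing gives $2\pi k\ge2\pi(m-1)$.

(iii) Such a set is compact and has finitely many components, each a point or a locally connected continuum. Menger's theorem \cite{Me} says that a point of order at least $m$ in such a continuum is the common endpoint of $m$ otherwise disjoint arcs. By (ii), every point has finite order, and only the finitely many branch points of $S$ in the set can have order above two. A continuum with these two properties is a finite graph \cite[Theorem 9.10]{Na}.
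\end{proof}

\section{Optimal transport to analytic targets}\label{sec: OT}

We make the following hypotheses.
\begin{enumerate}[(I)]
\item $\Omega,\Lambda\subset\R^2$ are bounded open sets. The boundary $\p\Lambda$ is a finite disjoint union of regular real-analytic Jordan curves, and $\Lambda$ lies locally on one side of it.
\item $\mu=f1_\Omega\,dx$ and $\nu=g1_\Lambda\,dy$ are probability measures, where $f$ and $g$ are positive and real-analytic on neighbourhoods of $\overline\Omega$ and $\overline\Lambda$.
\end{enumerate}
The optimal map from $\mu$ to $\nu$ for the cost $|x-y|^2$ is $T=\nabla u$, with $u:\R^2\to\R$ convex \cite{Br}. Set
\[
\Sigma:=\{x\in\Omega\mid\p u(x)\not\subset\Lambda\}.
\]
Let $\kappa$ be the curvature of $\p\Lambda$, signed to be positive where the \emph{complement} of $\Lambda$ is convex. By analyticity, $\kappa$ has finitely many zeros. The proof of the following theorem is completed at the end of Section \ref{sec: analytic}.

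\begin{thm}[Structure of the singular set]\label{thm: main}
Assume (I) and (II). Then $\Sigma$ is the closure in $\Omega$ of the set where $u$ is not differentiable, and $T$ is an analytic diffeomorphism from $\Omega\setminus\Sigma$ onto an open subset of $\Lambda$. There is a set $V\subset\Sigma$ with no accumulation point in $\Omega$ such that:
\begin{enumerate}[(i)]
\item $\Sigma\setminus V$ is an embedded real-analytic curve across which $T$ jumps. Near each of its points, the restrictions of $T$ to the two sides extend across it as analytic diffeomorphisms.
\item Near any $x\in\Sigma$, the set $\Sigma$ consists of $x$ and a finite number $m(x)\ge0$ of arcs which issue from $x$, are otherwise disjoint, and are $C^1$ up to $x$.
\item If $m(x)\ge1$, then $\p u(x)$ meets $\p\Lambda$ in exactly $m(x)$ points and is their convex hull. If $m(x)=1$, then $\kappa>0$ at this one point. If $m(x)=0$, then $\p u(x)$ is a convex body bounded by a component of $\p\Lambda$.
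\item If $\Omega$ is convex, then $V$ is finite and $\Sigma\cup\p\Omega$ is a finite graph. In particular, $\Sigma$ consists of finitely many points and analytic curves.
\end{enumerate}
\end{thm}

We begin with a form of Alexandrov's planar strict convexity theorem.

\begin{lem}[Strict convexity]\label{lem: strict}
Let $w$ be convex and Lipschitz on a convex body in $\R^2$, with $\det D^2w\ge\lambda>0$ a.e. Then $w$ is strictly convex on the closed body.
\end{lem}

\begin{proof}
Otherwise, after affine changes, $w$ is defined on $[-2,2]\times[0,1]$ and vanishes on its bottom side, so that $|w|\le Cx_2$. Convexity gives $\int_{-1}^1w_{11}\,dx_1\le Cx_2$. The Cauchy--Schwarz inequality then yields $\int_{-1}^1w_{22}\,dx_1\ge1/(Cx_2)$ for a.e.\ $x_2$. This contradicts $\int_0^1w_{22}\,dx_2\le C$.
\end{proof}

To treat the local and global assertions together, we fix $K$ and $K_0$ in one of two ways. Either $K\subset\Omega$ is a closed disc and $K_0=\interior K$, or $\Omega$ is convex and $K=K_0=\overline\Omega$. Define
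\begin{equation}\label{eqn: v}
v(y):=\max_{x\in K}\,[x\cdot y-u(x)].
\end{equation}
Since $\det D^2u=f/g(T)$ a.e., Lemma \ref{lem: strict} shows that the maximizer is unique. Hence $v\in C^1(\R^2)$. We write
\[
X:=\nabla v,\qquad O:=X^{-1}(K_0),\qquad E:=X(O\cap\p\Lambda).
\]
The set $O$ is open. The \emph{fibres} $X^{-1}(x)$ are convex, $v$ is affine on each of them, and $X^{-1}(x)=\p u(x)$ for $x\in\interior K$.

\begin{lem}[The inverse map]\label{lem: inverse}
For Borel sets $A\subset O$ we have $\mu(X(A))=\nu(A)$. In $O\cap\Lambda$ the function $v$ is analytic, $D^2v>0$, and
\begin{equation}\label{eqn: MA}
\det D^2v=\rho:=g(y)/f(\nabla v).
\end{equation}
The map $X$ is a diffeomorphism of $O\cap\Lambda$ onto $K_0\setminus E$, with inverse $T$. The set $E$ is closed in $K_0$ and has measure zero. It equals $\Sigma\cap K_0$ when $K$ is a disc in $\Omega$, and $\Sigma\cup\p\Omega$ when $K=\overline\Omega$.
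\end{lem}

\begin{proof}
Suppose $x\in\Omega$ and $y=\nabla u(x)\in O$. If $x\in K$, then $x=X(y)$. If $x\notin K$, then $K$ is a disc and $u$ is affine on the segment from $X(y)\in\interior K$ to $x$, which Lemma \ref{lem: strict} forbids. So $X(A)$ and $T^{-1}(A)$ agree up to a null set, proving the first claim. Thus \eqref{eqn: MA} holds in $O\cap\Lambda$ in the Alexandrov sense. There $v$ is strictly convex by Lemma \ref{lem: strict}, hence smooth by Caffarelli's interior theory \cite{Fbook}, hence analytic.

Strict convexity also shows that a fibre meeting $O\cap\Lambda$ is a single point. The compact set $X(\overline\Lambda)$ contains almost every point of $K$, so it equals $K$. Therefore $K_0$ is the disjoint union of the open set $X(O\cap\Lambda)$ and the null set $E$. The remaining claims follow.
\end{proof}

A \emph{chord} is a nondegenerate segment in a fibre over a point of $E$. Chords do not meet $\Lambda$.

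The problem is preserved by translations of $x$ and $y$, by dilations of $x$, and by the linear changes $(x,y)\mapsto(M^{-T}x,My)$. Near a point of $O\cap\p\Lambda$ we use a \emph{boundary chart}, in which the point is the origin and
\[
\Lambda=\{P>0\},\qquad P:=y_2-\phi(y_1),\qquad\phi(0)=\phi'(0)=0.
\]
The sign of $\kappa$ is that of $-\phi''$. Since $x_2=v_{y_2}$ increases strictly with $y_2$ in $\Lambda$, we may use $(s,c):=(y_1,x_2)$ as coordinates on $\overline\Lambda$ near the origin. They range over the region above the graph of the continuous function $\xi(s):=X_2(s,\phi(s))$. The partial Legendre transform $\Phi(s,c):=v-cy_2$ satisfies $\Phi_s=x_1$, $\Phi_c=-y_2$ and
\begin{equation}\label{eqn: Phi}
\Phi_{ss}+\rho\,\Phi_{cc}=0,\qquad\rho=g(s,-\Phi_c)/f(\Phi_s,c).
\end{equation}

Finally, we record two facts from function theory.
\begin{enumerate}[(F1)]
\item Suppose $W$ is $C^1$ on a bounded domain and $|W_{\bar z}|\le k|W_z|+C|W|$ with $k<1$. Then $W=e^\sigma H\circ\chi$, where $\sigma$ is continuous on $\C$, $\chi$ is a $\frac{1+k}{1-k}$-quasiconformal homeomorphism of $\C$, and $H$ is holomorphic. If $C=0$, one may take $\sigma=0$. See \cite{BN,AIM}.
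\item Let $H$ be holomorphic and nonzero in the upper half-disc of radius $\delta$, and continuous up to its diameter. Suppose its values lie in a sector with vertex $0$ and opening $\theta<\pi/q$. Then
\[
\int_{-\delta/2}^{\delta/2}|H(t)|^{-q}\,dt\le C(\delta,\theta,q)\,|H(i\delta/2)|^{-q}.
\]
Indeed, after rotating the sector, $\re H^{-q}$ is harmonic and bounded below by $\cos(q\theta/2)|H|^{-q}$, so the Poisson representation applies.
\end{enumerate}

\section{Absence of short chords at points of zero curvature}\label{sec: chords}

The conical solutions of the next section exist only where $\kappa>0$. Here we show that they are not needed elsewhere. The tool is a gradient estimate of Bernstein type, localized by Pogorelov's cut-off.

\begin{prop}[H\"older continuity of the inverse map]\label{prop: Holder}
If $y_0\in O\cap\p\Lambda$ is an extreme point of its fibre, then $X$ is H\"older continuous with exponent $1/2$ in a neighbourhood of $y_0$.
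\end{prop}

\begin{proof}
Work in a boundary chart at $y_0$, on a small ball $B\Subset O$ centred at $y_0$ where $|\phi'|\le1/2$. There is an affine function $\ell$ with $\ell(y_0)>v(y_0)$ and $\ell<v$ on $\p B$. Otherwise the convex envelope of $v|_{\p B}$ would agree with $v$ at $y_0$, and $y_0$ would be a convex combination of points of $\p B$ in its fibre.

We first regularize. The measure $T_\#(\mu|_K)$ has density $g1_\Lambda$ in $B$. Replace this density in $B$ by $g\,\theta_j(P)$, where $0<\theta_j\le1$ is smooth and nondecreasing and $\theta_j\to1_{(0,\infty)}$. Then multiply the whole measure by a constant to restore its mass, and call its density $g_j$. Define $v_j$ by \eqref{eqn: v} from the optimal potential between $\mu|_K$ and $g_j\,dy$. As in Lemma \ref{lem: inverse}, $v_j$ is smooth in $B$, with $\det D^2v_j=g_j/f(\nabla v_j)$. The optimal potential on $K$ is unique up to a constant, so after normalization $v_j\to v$ in $C^1(\overline B)$. Taking $B$ small and $j$ large, we may assume
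\begin{equation}\label{eqn: osc}
\operatorname{osc}_B\nabla v_j\le\min\{1,1/(2C_f)\},\qquad C_f:=1+\max_K|\nabla\log f|.
\end{equation}
For unit vectors $e$ whose components satisfy $|e\cdot e_1|\le e\cdot e_2$, we have $\p_eP>0$. Hence $\p_e\log g_j\ge-C$ in $B$, uniformly in $j$.

Fix such an $e$ and a point $z\in B$. Let $w\ge0$ be $v_j$ minus its tangent plane at $z$, and put $r:=(\p_ew)_+\le1$ and $\eta:=(\ell-v_j)_+$. We claim that
\begin{equation}\label{eqn: claim}
w\ge\epsilon\,\eta\,F(r)\quad\text{in }B
\end{equation}
for $F(r)=r^4$ and some $\epsilon>0$ independent of $j$, $z$ and $e$. If not, $w-\epsilon\eta F(r)$ has a negative interior minimum, at which $\eta,r>0$. Write $L=v_j^{ab}\p_{ab}$, where $(v_j^{ab})=(D^2v_j)^{-1}$. At this point
\begin{gather*}
Lw=2,\qquad L\eta=-2,\qquad Lr\ge-C-C_f|\nabla r|,\\
L(\eta F)=\eta F''\p_er+\eta F'Lr+2F'\p_e\eta-2F,\\
\nabla w=\epsilon\eta F'\nabla r+\epsilon F\nabla\eta .
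\end{gather*}
The last identity gives $\epsilon\eta F'\p_er=r-\epsilon F\p_e\eta$ and $\epsilon\eta F'|\nabla r|\le|\nabla w|+C\epsilon F$. Inserting these into $L(w-\epsilon\eta F)\ge0$, we obtain
\begin{equation}\label{eqn: contact}
\frac{rF''}{F'}\le2+C_f|\nabla w|+C\epsilon\Big(F+F'+\frac{FF''}{F'}\Big).
\end{equation}
For $F=r^4$ the left side is $3$. By \eqref{eqn: osc} this is impossible for small $\epsilon$, which proves the claim.

Near $y_0$, the function $\eta$ is bounded below. Thus $\psi(t):=w(z+te)$ satisfies $(\psi')^4\le C\psi\le Ct\psi'$ for small $t>0$, and so $\psi'(t)\le Ct^{1/3}$. This holds for all $z$ near $y_0$ and for two independent directions $e$. By convexity, the $v_j$ are uniformly $C^{1,1/3}$ near $y_0$.

Now repeat the argument on a smaller ball, with a new $\ell$ and with $F(r)=r^3+r^{7/2}$. Since $w\ge0$ is uniformly $C^{1,1/3}$, we have $|\nabla w|\le Cw^{1/4}$. At a negative minimum this gives $|\nabla w|\le C\epsilon^{1/4}r^{3/4}$. On the other hand, $rF''/F'\ge2+\sqrt r/4$. So \eqref{eqn: contact} becomes
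\[
\sqrt r/4\le C\epsilon^{1/4}r^{3/4}+C\epsilon r^2,
\]
which is again impossible for small $\epsilon$. Hence \eqref{eqn: claim} holds with this $F$. As before, $\psi'(t)\le Ct^{1/2}$, and the $v_j$ are uniformly $C^{1,1/2}$ near $y_0$. Let $j\to\infty$.
\end{proof}

\begin{lem}[Chords near a zero of the curvature]\label{lem: flat}
Let $y_0\in O\cap\p\Lambda$ satisfy $\kappa(y_0)=0$, and suppose $\kappa>0$ at points arbitrarily close to $y_0$. Then $X$ is $\frac12$-H\"older near $y_0$ and is injective on an arc of $\p\Lambda$ around $y_0$. Moreover, chords which join a point of $\p\Lambda$ near $y_0$ to another point of $\p\Lambda$ leave $\p\Lambda$ at an angle bounded away from zero.
\end{lem}

\begin{proof}
By analyticity, $\phi<0$ on one side of $0$ in a boundary chart at $y_0$. So every segment centred at $y_0$ meets $\Lambda$. Thus $y_0$ is extreme in its fibre, and Proposition \ref{prop: Holder} applies.

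Fix a small $\epsilon>0$ and a neighbourhood of $y_0$ in which $|\phi''|\le\epsilon$. We claim that it contains no chord $I$ of length $\delta$ which issues from $\p\Lambda$ at an angle of at most $\epsilon\delta$. On such a chord, $|P|\le t:=4\epsilon\delta^2$. Subtract an affine function so that $v\ge0$ and $v=0$ on $I$. Then $v\le Ct^{3/2}$ on $I+[0,4t]e_2$. Let $I'$ be the middle half of $I$. The parallelogram $R:=I'+[2t,3t]e_2$ lies in $\Lambda$. On $R$, the derivative of $v$ is $O(t^{3/2}/\delta)$ in the direction of $I$ and $O(t^{1/2})$ in the direction $e_2$. By Lemma \ref{lem: inverse},
\[
\delta t\le C|R|\le C|X(R)|\le Ct^2/\delta,
\]
with $C$ independent of $\epsilon$. Thus $1\le C\epsilon$, and the claim holds once $\epsilon$ is small.

Two points of $\p\Lambda$ very close to $y_0$ with the same image under $X$ would span such a chord. So $X$ is injective on an arc around $y_0$. Consequently the chords in the last assertion have length at least some fixed small $\delta>0$. Applying the claim to their initial pieces of length $\delta$ bounds their angles below by $\epsilon\delta$.
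\end{proof}

\begin{cor}[Local injectivity]\label{cor: injective}
If $y_0\in O\cap\p\Lambda$ and $\kappa(y_0)\le0$, then $X$ is injective on an arc of $\p\Lambda$ around $y_0$.
\end{cor}

\begin{proof}
If $\kappa\le0$ near $y_0$, then $\phi$ is strictly convex, and the segment between two nearby boundary points meets $\Lambda$. Otherwise Lemma \ref{lem: flat} applies.
\end{proof}

\section{A Schwarz reflection across the tears}\label{sec: Schwarz}

Fix a boundary chart at $y_0\in O\cap\p\Lambda$. For $a$ near $X(y_0)$, let $\Phi^a$ solve \eqref{eqn: Phi} with the Cauchy data
\[
\Phi^a=a_1s,\qquad\Phi^a_c=-\phi(s)\qquad\text{on }\{c=a_2\}.
\]
By the Cauchy--Kovalevskaya theorem, $\Phi^a(s,c)$ exists and is jointly analytic in $(a,s,c)$ on a fixed neighbourhood. On $\{c=a_2\}$ the equation gives $\Phi^a_{cc}=0$ and $\rho\,\Phi^a_{ccc}=\phi''$. Therefore
\begin{equation}\label{eqn: cone}
\begin{aligned}
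x_1^a&:=\Phi^a_s=a_1-\phi'(s)(c-a_2)+O(|c-a_2|^3),\\
y_2^a&:=-\Phi^a_c=\phi(s)+A(a,s,c)\,(c-a_2)^2,
\end{aligned}
\end{equation}
where $A$ is analytic and equals $-\phi''(s)/(2\rho)$ when $c=a_2$.

Suppose now that $\kappa(y_0)>0$, so that $A>0$. Then $\tau^a:=(c-a_2)\sqrt A$ can replace $c$ as an analytic coordinate. For small $c-a_2>0$ we have $\Phi^a_{cc}<0$ and $\tau^a=\sqrt P$. Inverting the partial Legendre transform gives a solution $v^a$ of \eqref{eqn: MA} in $\Lambda$ near $y_0$, with $D^2v^a>0$ and
\begin{equation}\label{eqn: va}
\nabla v^a(y)=a+\sqrt P\,R(a,y_1,\sqrt P),\qquad R\text{ analytic}.
\end{equation}
We call $v^a$ the \emph{conical solution with apex $a$}.

\begin{lem}[Uniqueness of conical solutions]\label{lem: unique}
Let $\tilde v$ be a smooth solution of \eqref{eqn: MA} in $\Lambda$ near $y_0$, with $D^2\tilde v>0$. Suppose $\tilde v$ is $C^1$ up to $\p\Lambda$ and $\nabla\tilde v=a$ there. Then $\nabla\tilde v=\nabla v^a$ near $y_0$.
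\end{lem}

\begin{proof}
The partial Legendre transform $\tilde\Phi$ of $\tilde v$ is defined on a half-disc in $\{c\ge a_2\}$. Let $\tilde\rho$ be its coefficient in \eqref{eqn: Phi}. The difference $w=\tilde\Phi-\Phi^a$ satisfies $w_{ss}+\tilde\rho\,w_{cc}=O(|\nabla w|)$. Hence $W=w_s-iw_c$ satisfies the hypothesis of (F1) in the variable $s+ic$. It is continuous up to the diameter and vanishes there. The holomorphic factor $H$ thus extends continuously by zero across a boundary arc, and Rad\'o's theorem gives $H\equiv0$.
\end{proof}

In particular, the conical solutions do not depend on the boundary chart.

\begin{lem}[The apex map]\label{lem: apex}
There is a neighbourhood $N$ in $\overline\Lambda$ of the set $\{y\in O\cap\p\Lambda\mid\kappa(y)>0\}$, and a continuous map $G:N\to\R^2$, such that
\[
\nabla v^{G(y)}(y)=X(y)\ \text{ on }N,\qquad G=X\ \text{ on }N\cap\p\Lambda.
\]
On each component of $N\cap\Lambda$, the map $G$ is analytic, and is either constant or reversing.
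\end{lem}

\begin{proof}
By \eqref{eqn: va}, $M:=\p_a\nabla v^a=I+O(\sqrt P)$. The implicit function theorem therefore defines $G(y)$ uniquely near $X(y)$, as an analytic function of $(X(y),y_1,\sqrt P)$. The local definitions agree on overlaps. Differentiating in $\Lambda$ gives
\[
M\,DG=D^2v-D^2v^a\quad\text{at }a=G(y).
\]
The two Hessians are positive definite. They have the same determinant, because the two gradients agree. So the eigenvalues of $D^2v^a$ relative to $D^2v$ have the form $\lambda$ and $1/\lambda$. It follows that $|DG|^2\le-C\det DG$, with $C$ locally bounded in $N\cap\Lambda$. Thus (F1) applies locally to the complex conjugate of $G$, with $\sigma=0$. Unless $G$ is constant, it is open, discrete and of negative local degree.
\end{proof}

\begin{defin}[Cone points]
A point $a\in E$ is a \emph{cone point} if $X=a$ on some arc of $\p\Lambda$.
\end{defin}

\begin{lem}[Cone points are isolated]\label{lem: conepoint}
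A cone point $a$ lies in $\Omega$ and is isolated in $E$. Its fibre is a convex body bounded by a component of $\p\Lambda$.
\end{lem}

\begin{proof}
Take a maximal open arc on which $X=a$, and let $y$ lie in its closure. Corollary \ref{cor: injective} gives $\kappa(y)>0$. By Lemma \ref{lem: unique}, $G=a$ on an open set adjacent to the arc near $y$. By analyticity, $G=a$ on a full neighbourhood of $y$ in $\overline\Lambda$. So the arc has no endpoint, and is a closed curve along which $\kappa>0$. It bounds a convex body surrounded by $\Lambda$. The fibre over $a$ is convex, contains the curve and misses $\Lambda$, so it equals this body. Fibres over $\p K$ are unbounded, so $a\in\Omega$. The rest of $\p\Lambda$ is a compact set whose image misses $a$, so $a$ is isolated in $E$.
\end{proof}

\begin{thm}[Schwarz reflection]\label{thm: Schwarz}
Let $x_0\in E$ not be a cone point, and set $Z:=X^{-1}(x_0)\cap\p\Lambda$. There is a disc $D$ centred at $x_0$ and a reversing map $S:D\to\R^2$ which fixes every point of $E\cap D$. Moreover, $S\circ X=G$ near each point of $Z$ at which $\kappa>0$.
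\end{thm}

\begin{proof}
By Corollary \ref{cor: injective}, the points of $Z$ where $\kappa\le0$ are isolated in the compact set $Z$. They are finite in number, since $Z\cap\{\kappa\le0\}$ is compact. Call them $y^1,\dots,y^l$. The remainder $Z'$ of $Z$ is compact. Choose pairwise disjoint relatively open neighbourhoods $N',N^1,\dots,N^l$ of $Z',y^1,\dots,y^l$ in $O\cap\overline\Lambda$.

On $N'$ put $\tilde G:=G$. Since $x_0$ is not a cone point, Lemma \ref{lem: apex} lets us take $N'$ so small that $\tilde G$ is reversing on $N'\cap\Lambda$. Next, $X$ embeds a closed boundary arc around $y^i$ in the plane. By the Schoenflies theorem, this embedding extends to a homeomorphism of $\R^2$, which we may choose to reverse orientation. Let $\tilde G$ be this homeomorphism on $N^i$, shrinking $N^i$ if necessary. Now $\tilde G$ is continuous on $\tilde N:=N'\cup\bigcup_iN^i$, reversing on $\tilde N\cap\Lambda$, and equal to $X$ on $\tilde N\cap\p\Lambda$.

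The fibre over $x_0$ meets $\overline\Lambda$ exactly in $Z$. By compactness, $X^{-1}(D)\cap\overline\Lambda\subset\tilde N$ for a small disc $D$ centred at $x_0$. We take $D\subset\interior K$ if $x_0\in\interior K$. Define $S$ on $D\cap K$ by
\[
S(X(y)):=\tilde G(y),\qquad y\in X^{-1}(D)\cap\overline\Lambda .
\]
This is unambiguous. A point outside $E$ has only one preimage $y$, while for $x\in E$ every preimage in $\overline\Lambda$ lies on $\p\Lambda$ and gives $S(x)=x$. Compactness of $\overline\Lambda$ and continuity of $\tilde G$ make $S$ continuous. Off $E$ we have $S=\tilde G\circ T$, which is reversing because $T$ is an orientation preserving diffeomorphism.

If $x_0\in\p K$, then $K=\overline\Omega$ and $\p K\subset E$. Translate so that $0\in\interior K$, and let $\|\cdot\|_K$ be the gauge of $K$. Extend $S$ to $D\setminus K$ by $S(x):=x/\|x\|_K^2$. This is an orientation reversing homeomorphism which fixes $\p K$.

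In either case, Theorem \ref{thm: fixed}(i) shows that $S$ is reversing on all of $D$.
\end{proof}

\section{Global structure of the tears}\label{sec: structure}

\begin{prop}[Finiteness of tears]\label{prop: graph}
Every point of $E$ has a neighbourhood in $E$ which is a finite graph. If $\Omega$ is convex, then $\Sigma\cup\p\Omega$ is a finite graph.
\end{prop}

\begin{proof}
Cone points are isolated. For any other $x_0\in E$, take $Z$, $D$ and $S$ from Theorem \ref{thm: Schwarz}. Cover $Z$ by the interiors of finitely many closed arcs of $\p\Lambda$ whose images under $X$ lie in $D$. The union of these images is a neighbourhood of $x_0$ in $E$, and it is a finite graph by Theorem \ref{thm: fixed}(iii). The last claim follows by taking $K=\overline\Omega$, for then $E$ is compact.
\end{proof}

The number $m(x)$ in Theorem \ref{thm: main} is now well defined. We call an open arc of $\Sigma$ on which $m=2$ an \emph{edge}.

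\begin{prop}[Subdifferentials along the graph]\label{prop: fibres}
Assertions (ii) and (iii) of Theorem \ref{thm: main} hold. Along an edge, $T$ has continuous and distinct one-sided limits $T^\pm\in\p\Lambda$. The edge is $C^1$, and $T^+-T^-$ is a normal vector pointing to the $+$ side. Locally, $T^\pm$ are homeomorphisms from the edge onto arcs of $\p\Lambda$.
\end{prop}

\begin{proof}
Let $x\in\Sigma$ and $Z=\p u(x)\cap\p\Lambda$. If $m(x)=0$, then $X$ is constant on the boundary arcs near $Z$, so Lemma \ref{lem: conepoint} applies.

Suppose $m=m(x)\ge1$. Then $x$ is not a cone point, so $Z$ contains no arc. Small Jordan neighbourhoods of $x$ are divided by $\Sigma$ into $m$ sectors. The cluster set of $T$ at $x$ along one sector is a nonempty connected subset of $Z$, hence a single point. Conversely, each $y\in Z$ has small neighbourhoods whose intersections with $\Lambda$ are connected. The map $X$ sends such an intersection into a single sector, so $y$ is the limit of $T$ along exactly one sector. Thus $Z$ has $m$ points. The extreme points of $\p u(x)$ are limits of gradients and so lie in $\overline\Lambda$. Hence $\p u(x)$ is the convex hull of $Z$.

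Applying this at each point of an edge gives the continuous, distinct limits $T^\pm$. At an endpoint of the edge in $\Omega$, they converge to the limits along the adjacent sectors. Boundary points near $T^+(x)$ are mapped by $X$ into the edge and are far from the values of $T^-$. So $X$ is a local inverse of $T^+$, and likewise of $T^-$.

For $x',x''$ on an edge, monotonicity of $\p u$ gives
\[
(T^+(x')-T^-(x''))\cdot(x'-x'')\ge0,\qquad(T^-(x')-T^+(x''))\cdot(x'-x'')\ge0.
\]
Secants therefore become orthogonal to $T^+-T^-$ as their endpoints approach a common point. So the edge is $C^1$ with this normal. Monotonicity also shows that the normal points to the $+$ side.

At an endpoint with $m\ge2$, the vector $T^+-T^-$ has a nonzero limit. At an endpoint with $m=1$, both $T^+$ and $T^-$ tend to the single point $y$ of $Z$, so the direction of $T^+-T^-$ tends to the tangent of $\p\Lambda$ at $y$. In both cases the edge is $C^1$ up to its endpoint. In the second case $X$ is not injective on any boundary arc around $y$, so $\kappa(y)>0$ by Corollary \ref{cor: injective}.
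\end{proof}

\section{Analyticity of the tears}\label{sec: analytic}

We first show that the chord from $T^-(x)$ to $T^+(x)$ meets $\p\Lambda$ transversally. This is the analogue of the obliqueness estimate in \cite{CL}.

\begin{lem}[Obliqueness]\label{lem: oblique}
Let $x$ lie on an edge, and suppose $\kappa(T^+(x))\ne0$. Then $T^+(x)-T^-(x)$ is transversal to $\p\Lambda$ at $T^+(x)$.
\end{lem}

\begin{proof}
If $\kappa>0$, a tangent chord would enter $\Lambda$. So let $\kappa<0$ and suppose the chord is tangent. Choose a boundary chart in which $x=T^+(x)=0$, $T^-(x)=(-\delta,0)$ and $\rho=1$ at the origin. Here $\phi\ge0$. Consider $W:=x_1+iy_2=\Phi_s-i\Phi_c$ as a function of $s+ic$ near $0$.

For $y\in\overline\Lambda$ near $0$, monotonicity against the two ends of the chord gives
\[
(\delta+y_1)x_1+y_2x_2\ge0,\qquad y_1x_1+y_2x_2\ge0 .
\]
The first inequality yields $x_1\ge-o(1)\,y_2$. So $W$ takes its values in a sector of opening less than $2\pi/3$, and $W\ne0$ in $\Lambda$. On the boundary, where $s<0$, the second inequality yields $x_1\le C|s||\xi(s)|$. Hence
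\begin{equation}\label{eqn: left}
|W|\le C(s^2+c^2)\qquad\text{on }\{c=\xi(s),\ s<0\}.
\end{equation}

The edge is a graph over the $x_2$-axis, so $\xi$ is strictly monotone. Extend $\xi$ monotonically to $\R$. After rotation through $\pm\pi/4$, the region $\{c>\xi(s)\}$ is the epigraph of a $1$-Lipschitz function. Let $\varphi$ map the upper half-plane conformally onto this region, fixing $0$ and $\infty$. The argument of $\varphi'$ varies in an interval of length $\pi/2$. Harnack's inequality then gives $|\varphi'|\le C(\im\zeta)^{-1/2}$ near $0$, so $|\varphi(\zeta)|\le C|\zeta|^{1/2}$.

By \eqref{eqn: Phi}, $|W_{\bar z}|\le\frac{|1-\rho|}{1+\rho}|W_z|$. Near $0$ we may therefore write $W\circ\varphi=H\circ\chi$, with $H$ holomorphic and $\chi$ a $\frac32$-quasiconformal self-map of the half-plane fixing $0$. The inverse of $\chi$ is $\frac23$-H\"older \cite{AIM}. So \eqref{eqn: left} gives $|H(t)|\le C|t|^{2/3}$ for real $t$ on one side of $0$. This contradicts (F2) with $q=3/2$.
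\end{proof}

At such a point we may choose \emph{adapted coordinates}: a boundary chart at $T^+(x)$ in which $x=0$, the point $T^-(x)$ lies on the negative $y_2$-axis, and $\rho=1$ at the origin. The edge is then the graph $x_2=h(x_1)$ of a $C^1$ function with $h'(0)=0$, and the $+$ side lies above it.

\begin{defin}[Good endpoints]\label{def: good}
The point $y=T^+(x)$ is \emph{good} if, in some adapted coordinates, one of the following holds:
\begin{enumerate}[(a)]
\item $\kappa(y)<0$;
\item $\kappa(y)>0$, and $G$ maps all points of $\Lambda$ near $y$ strictly below the graph of $h$;
\item $\kappa(y)>0$, and $X$ is $\frac12$-H\"older near $y$ with a constant $C_0$ such that $16C_0^2|\phi''(0)|\le1$.
\end{enumerate}
The definition for $T^-(x)$ is symmetric. Let $V$ consist of those $x\in\Sigma$ for which $m(x)\ne2$ or one of $T^\pm(x)$ is not good.
\end{defin}

\begin{lem}[Vertices do not accumulate]\label{lem: V}
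The set $V$ has no accumulation point in $K_0$.
\end{lem}

\begin{proof}
Since $E$ is closed in $K_0$ and cone points are isolated, it suffices to consider a point $x_0$ as in Theorem \ref{thm: Schwarz}. Let $x\in\Sigma\setminus\{x_0\}$ be close to $x_0$. Then $m(x)=2$, and $x$ is not a branch point of $S$. The point $y=T^\pm(x)$ is close to $Z$, and $\kappa(y)\ne0$ because $\kappa$ has finitely many zeros. If $\kappa(y)<0$, then (a) holds.

Otherwise there are two possibilities. The first is that $S\circ X=G$ near $y$. Near $x$, the map $S$ is an orientation reversing homeomorphism fixing the edge, so it exchanges the two sides. This gives (b). The second is that $y$ is close to a point of $Z$ of the kind considered in Lemma \ref{lem: flat}. The chord at $y$ is then uniformly transversal, so the change to adapted coordinates and its inverse can be taken uniformly bounded. Thus $C_0$ stays bounded while $\kappa(y)\to0$ as $x\to x_0$. This gives (c).
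\end{proof}

The role of goodness is to confine the difference between $\Phi$ and the solutions \eqref{eqn: cone} to little more than a half-plane. For $a$ on the edge, define on $\overline\Lambda$
\[
W^a:=\big(x_1-x_1^a(s,c)\big)+i\sqrt\rho\,\big(y_2-y_2^a(s,c)\big),
\]
where $x=X(y)$ and $(s,c)=(y_1,x_2)$.

\begin{lem}[A sector condition]\label{lem: sector}
Let $T^+(x)$ be good, use the adapted coordinates of Definition \ref{def: good}, and let $\epsilon>0$. For all $y\in\Lambda$ and all $a$ on the edge sufficiently near the origin,
\[
W^a\ne0\qquad\text{and}\qquad\im W^a\ge-\epsilon|\re W^a|.
\]
For $y\in\p\Lambda$ near the origin, $|W^a|\le C|x_1-a_1|$.
\end{lem}

\begin{proof}
By \eqref{eqn: cone}, $\im W^a=\sqrt\rho\,[P-A(c-a_2)^2]$. On $\p\Lambda$ we have $P=0$ and $|c-a_2|\le|x_1-a_1|$, which gives the last claim. Below, $o(1)$ denotes a quantity tending to zero as the neighbourhood shrinks. In particular $h'$ and $\phi'$ are $o(1)$.

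In case (a) we have $A<0$, so $\im W^a>0$.

In case (c), let $x'=X(s,\phi(s))$. This point lies on the edge, and $|x-x'|\le C_0\sqrt P$. We have
\[
|x_2'-a_2|\le o(1)|x_1'-a_1|,\qquad|x_1-a_1|\le|\re W^a|+o(1)|c-a_2|.
\]
Hence $|c-a_2|\le2C_0\sqrt P+|\re W^a|$. Since $A\le|\phi''(0)|$, it follows that
\[
P-A(c-a_2)^2\ge P/2-C|\re W^a|^2 .
\]
This suffices, because $P>0$ and $W^a=o(1)$.

In case (b), let $b=G(y)$. Then $x_1=x_1^b(s,c)$, $y_2=y_2^b(s,c)$, $c>b_2$ and $b_2<h(b_1)$. In particular $b\ne a$. Let $A_0>0$ be the value of $A$ at the origin. By \eqref{eqn: cone},
\[
\nabla_ax_1^a=(1,0)+o(1),\qquad\nabla_ay_2^a=o(1),\qquad\nabla_a\tau^a=(0,-\sqrt{A_0})+o(1).
\]
If $|b_2-a_2|\le|b_1-a_1|$, then $|\re W^a|\ge|b_1-a_1|/2>0$ and $|\im W^a|\le o(1)|b_1-a_1|$, as required.

Otherwise $d:=a_2-b_2>|b_1-a_1|$, since $b$ lies below the edge. Then $\tau^b-\tau^a\ge\sqrt{A_0}\,d/2$. If $c\ge a_2$, we have $\tau^a\ge0$. If $c<a_2$, then $0<c-b_2<d$, so $|x_1-a_1|\le2d$. As $c>h(x_1)$, this gives $a_2-c\le o(1)d$, whence $|\tau^a|\le o(1)d$. Either way $\tau^b>|\tau^a|$. Thus $\im W^a=\sqrt\rho\,[(\tau^b)^2-(\tau^a)^2]>0$.
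\end{proof}

\begin{thm}[Analytic tears]\label{thm: analytic}
Near each point of $\Sigma\setminus V$, the edge is real-analytic, and the two restrictions of $T$ extend across it as analytic diffeomorphisms.
\end{thm}

\begin{proof}
In Steps 1 and 2 we treat the $+$ side, in its adapted coordinates. The $-$ side is treated in the same way in its own.

\emph{Step 1: a conformal parameter.} Let $N\subset\overline\Lambda$ be a small closed one-sided Jordan neighbourhood of the origin. By monotonicity, $z=y+X(y)$ is a homeomorphism on $N$, and $x$ and $y$ are $1$-Lipschitz functions of $z$. Let $\lambda_1,\lambda_2$ be the eigenvalues of $D^2v$. In the coordinate $z$, the metric $D^2v$ has eigenvalues $\lambda_i/(1+\lambda_i)^2$. Since $\lambda_1\lambda_2=\rho$, their ratio lies between $\rho$ and $1/\rho$.

The measurable Riemann mapping theorem and Carath\'eodory's theorem \cite{AIM} now give a homeomorphism $\zeta\mapsto y(\zeta)$ from the closed upper half-disc onto $N$. It is conformal for $D^2v$ in the interior, sends the diameter onto $N\cap\p\Lambda$, and fixes $0$. The map $z(\zeta)$ is quasiconformal and bounded, so $x(\zeta)$ and $y(\zeta)$ belong to $W^{1,2}$. With $\star$ the Hodge star of $\zeta$, equation \eqref{eqn: MA} becomes
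\begin{equation}\label{eqn: CR}
dy_2=\rho^{-1/2}\star dx_1,\qquad dx_2=\rho^{1/2}\star dy_1 .
\end{equation}
Put $Q:=x_2-h(x_1)$. Then
\[
dP=\rho^{-1/2}\star dx_1-\phi'\,dy_1,\qquad dQ=\rho^{1/2}\star dy_1-h'\,dx_1 .
\]
Near $0$, the quantities $\rho-1$, $\phi'$ and $h'$ are small, so we can solve these relations for the closed forms $dx_1$ and $dy_1$. Hence $(P,Q)$ is a weak solution of a linear system in divergence form, and it vanishes on the diameter. The coefficients are close to those of the Laplacian, and are analytic functions of $\rho(x,y)$, $\phi'(y_1)$ and $h'(x_1)$.

We apply the $L^p$ and Schauder theory for the Dirichlet problem \cite[Chapter 6]{Mo}, and recover $(x,y)$ from the relations above. As the coefficients are continuous, $(x,y)\in W^{1,p}$ near $0$ for every $p<\infty$. If the coefficients are $C^{k,\gamma}$ with $k\ge0$ and $0<\gamma<1$, then $(x,y)\in C^{k+1,\gamma}$ up to the diameter.

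\emph{Step 2: nondegeneracy.} By \eqref{eqn: CR} and equation \eqref{eqn: Phi} for $\Phi^a$,
\[
\rho^{-1/2}\star dx_1^a-dy_2^a=(\rho^{-1}\Phi^a_{ss}+\Phi^a_{cc})\,dc=O(|W^a|)\,dc .
\]
Subtracting this from the first equation of \eqref{eqn: CR} gives
\[
|W^a_{\bar\zeta}|\le C|\nabla(x,y)|\,|W^a|,\qquad|\nabla(x,y)|\in L^4 .
\]
Let $\sigma$ be the Cauchy transform of $W^a_{\bar\zeta}/W^a$ over the half-disc of radius $\delta$. Then $|\sigma|\le C\delta^{1/2}$, and $e^{-\sigma}W^a$ is holomorphic. For small $\delta$, Lemma \ref{lem: sector} places its values in a fixed sector of opening less than $10\pi/9$. By continuity, $|W^a(i\delta/2)|$ is bounded below uniformly for $a$ near $0$.

Take $a=x(t')$, with $t'$ a point of the diameter near $0$. Then (F2) and the boundary estimate of Lemma \ref{lem: sector} give
\[
\int_{-\delta/2}^{\delta/2}|x_1(t)-x_1(t')|^{-9/10}\,dt\le C .
\]
Since $x_1$ is monotone on the diameter, we conclude that
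\begin{equation}\label{eqn: lower}
|t-t'|^{10/9}\le C|x_1(t)-x_1(t')|\qquad\text{for $t,t'$ near $0$.}
\end{equation}

\emph{Step 3: smoothness.} By Step 1, $(x,y)\in C^{9/10}$. Together with \eqref{eqn: lower}, this shows that $T^+$ is $C^{4/5}$ along the edge. The same holds for $T^-$. The normal to the edge is $T^+-T^-$, so $h\in C^{1,4/5}$. The coefficients in Step 1 are therefore $C^{2/3}$, and $(x,y)\in C^{1,2/3}$ on both sides. Now \eqref{eqn: lower} forces $dx_1/dt\ne0$.

Suppose $(x,y)\in C^{k,2/3}$ on both sides, with $k\ge1$. Then $T^\pm$, and hence $h'$, are $C^{k,2/3}$ functions of $x_1$. So $(x,y)\in C^{k+1,2/3}$. By induction, $h$ and both parametrizations are $C^\infty$. Moreover $dP\ne0$ at $\zeta=0$, by \eqref{eqn: CR}.

\emph{Step 4: analyticity.} Use the adapted coordinates of the $+$ side for both sides. The two arcs of $\p\Lambda$ are graphs $y_2=\phi^\pm(y_1)$, by Lemma \ref{lem: oblique}. By Step 3,
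\[
(t,p):=(x_1,\,y_2-\phi^\pm(y_1))
\]
are smooth coordinates on each side, ranging over $\{\pm p\ge0\}$. Regard $s=y_1$ and $c=x_2$ as the unknowns. The identities $g\,dy_1\wedge dy_2=f\,dx_1\wedge dx_2$ and $\sum_idx_i\wedge dy_i=0$ become
\begin{equation}\label{eqn: hodograph}
g\,s_t=f\,c_p,\qquad s_p+c_t+(\phi^\pm)'(s)\,(c_ts_p-c_ps_t)=0 .
\end{equation}
On $\{p=0\}$, the two sides share the edge, and the chord is normal to it:
\begin{equation}\label{eqn: transmission}
c^+=c^-,\qquad c^+_t\,\big(\phi^+(s^+)-\phi^-(s^-)\big)+s^+-s^-=0 .
\end{equation}
After the reflection $p\mapsto-p$ on the $-$ side, this is an analytic boundary value problem for four unknowns on a half-disc.

At the origin $c_t=0$. Writing $k=(\phi^\pm)'(s)$ there, the principal symbol of the linearization of \eqref{eqn: hodograph} at frequency $\omega$ has determinant
\[
g\,\omega_1^2+f\,(\omega_2-kc_p\,\omega_1)^2 .
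\]
So the system is elliptic. The principal parts of the linearized boundary conditions are $\dot c^+=\dot c^-$ and $\dot c_t^+=0$. A solution of the frozen problem which oscillates in $t$ and decays in $|p|$ therefore has $\dot c^\pm=0$ on the boundary. Each $\dot c^\pm$ solves the scalar elliptic equation with the above symbol, so it vanishes identically. Then $\dot s^\pm=0$ by the first equation. This verifies the complementing condition.

Morrey's theorem \cite[Section 6.8]{Mo} states that smooth solutions of an analytic elliptic system with complementing analytic boundary conditions are analytic up to a flat boundary. Thus $s^\pm$ and $c^\pm$ are analytic up to $\{p=0\}$. In particular $h(t)=c^+(t,0)$ is analytic.

Finally, $s^\pm(t,0)$ is strictly monotone. If its derivative vanished at $t=0$, then $T^\pm$ would vary by $O(|t|^3)$ along the edge. Proposition \ref{prop: Holder} applies at the ends of the chord, and would give $|t|\le C|t|^{3/2}$, which is false. So $s_t\ne0$, and $c_p\ne0$ by \eqref{eqn: hodograph}. Both $(t,p)\mapsto x$ and $(t,p)\mapsto y$ therefore extend as analytic local diffeomorphisms.
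\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: main}]
Let $K$ range over the closed discs in $\Omega$. Lemma \ref{lem: inverse} shows that $\Sigma$ is closed in $\Omega$ and that $T$ is an analytic local diffeomorphism from $\Omega\setminus\Sigma$ into $\Lambda$. It is injective by Lemma \ref{lem: strict}. By Proposition \ref{prop: fibres}, $u$ fails to be differentiable at each point of $\Sigma$ other than the tips, where $m=1$, and these are limits of edge points. Lemma \ref{lem: V} shows that $V$ does not accumulate in $\Omega$. Theorem \ref{thm: analytic} gives (i), and Proposition \ref{prop: fibres} gives (ii) and (iii). If $\Omega$ is convex, take $K_0=\overline\Omega$ in Lemma \ref{lem: V} and Proposition \ref{prop: graph} to obtain (iv).
\end{proof}

\appendix
\section{Failure of finiteness without analyticity}

In the following example both domains are round and the source density is constant. Only the analyticity of $g$ is given up.

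\begin{prop}[Infinitely many tears]
Let $\Omega=\{|x|<\sqrt3\}$ and $\Lambda=\{1<|y|<2\}$. There is a positive $g\in C^\infty(\overline\Lambda)$ such that, for the optimal map from the uniform measure on $\Omega$ to $g\,dy$, the set $\Sigma$ consists of infinitely many segments issuing from the origin.
\end{prop}

\begin{proof}
Choose unit vectors $\omega_j$ and numbers $0<t_j<1$ so that the caps $\{|y|\le1,\ y\cdot\omega_j>t_j\}$ are pairwise disjoint. Let $\beta_j$ be smooth functions which vanish on $(-\infty,t_j]$ and satisfy $\beta_j''>0$ on $(t_j,\infty)$. If they are small enough, then
\[
\bar v(y):=\sum_j\beta_j(y\cdot\omega_j)
\]
is smooth and convex on the closed unit disc, and as small as we please in $C^{10}$. Its gradient image is the union of the segments $[0,\beta_j'(1)]\,\omega_j$. We extend $\bar v$ to $\Lambda$.

In polar coordinates $(r,\theta)$, we seek the extension $v$ through its transform $\Phi(\theta,c)=v-cr$, where $c=v_r$. Then $r=-\Phi_c$. Writing $b:=-\Phi_{cc}=1/v_{rr}$, a direct computation gives
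\[
br^2(\det D^2v-1)=\mathcal E[\Phi]:=\Phi_{\theta\theta}+rc+\frac{2\Phi_\theta}{r}\Phi_{c\theta}+\Big(r^2+\frac{\Phi_\theta^2}{r^2}\Big)\Phi_{cc}.
\]
The equation $\mathcal E=0$ is elliptic. It has the radial solution $\Phi^0$ with $\Phi^0(0)=0$ and $\Phi^0_c=-\sqrt{1+c^2}$.

On the curve $c=\xi(\theta):=\bar v_r(1,\theta)$, prescribe $\Phi=\bar v-\xi$ and $\Phi_c=-1$. These data and the equation determine all derivatives of $\Phi$ along the curve. Those of order at most three are close in $C^3$ to the corresponding derivatives of $\Phi^0$. By Borel's lemma, there is a smooth $\Phi$ on $\{\xi\le c\le2\}$ with these data such that $\mathcal E[\Phi]$ vanishes to infinite order on the curve. Cutting off the higher Taylor terms at small distances, we arrange that $\Phi$ is close to $\Phi^0$ in $C^3$ and equals $\Phi^0$ for $c\ge1$.

On the curve, the equation $\mathcal E=0$ reads
\[
b\,\big(1+(\xi'-\bar v_\theta)^2\big)=\bar v_{\theta\theta}+\bar v_r ,
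\]
and the right side is nonnegative because $\bar v$ is convex. Also $b_c$ is close to $(1+c^2)^{-3/2}$. Hence $b\ge(c-\xi)/C$. So $(\theta,c)\mapsto(\theta,r)$ is invertible, and it defines $v$ on $\overline\Lambda$.

The function $\mathcal E[\Phi]$ is small in $C^1$ and vanishes on the curve. Thus $\det D^2v=1+\mathcal E[\Phi]/(br^2)$ lies between $1/2$ and $2$. Each differentiation in $y$ costs only a bounded power of $c-\xi$. Therefore $\det D^2v-1$ is smooth on $\overline\Lambda$ and vanishes to infinite order on the unit circle.

Together, $v$ and $\bar v$ form a $C^1$ function on $\{|y|\le2\}$. It is locally convex off the unit circle, hence convex. Near $|y|=2$ it is radial, with $v_r=\sqrt3$ on that circle. Its gradient thus maps $\Lambda$ diffeomorphically onto $\Omega$ minus the segments above. Take $g:=\det D^2v/|\Omega|$. The Legendre transform $u$ of this convex function is then the optimal potential, and $\Sigma$ is the union of the segments. At each interior point of a segment, $\p u$ is a chord of the unit circle, so every segment is a tear.
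\end{proof}

\begin{thebibliography}{99}

\bibitem{AIM} K. Astala, T. Iwaniec and G. Martin. \emph{Elliptic Partial Differential Equations and Quasiconformal Mappings in the Plane}. Princeton University Press, 2009.

\bibitem{BN} L. Bers and L. Nirenberg. On a representation theorem for linear elliptic systems with discontinuous coefficients and its applications. In \emph{Convegno Internazionale sulle Equazioni Lineari alle Derivate Parziali (Trieste, 1954)}. Cremonese, 1955.

\bibitem{Br} Y. Brenier. Polar factorization and monotone rearrangement of vector-valued functions. \emph{Comm. Pure Appl. Math.} 44 (1991).

\bibitem{Ca} L. A. Caffarelli. The regularity of mappings with a convex potential. \emph{J. Amer. Math. Soc.} 5 (1992).

\bibitem{CLLLW} S. Chen, Q.-R. Li, Y. Li, J. Liu and X. Wu. Hausdorff dimension of the singular set in optimal transport. arXiv:2610.28228.

\bibitem{CLL} S. Chen, Y. Li and J. Liu. Optimal (partial) transport to non-convex polygonal domains. arXiv:2311.15655.

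\bibitem{CL} S. Chen and J. Liu. Regularity of singular set in optimal transportation. \emph{Invent. Math.} (2025); arXiv:2210.13841.

\bibitem{DF} G. De Philippis and A. Figalli. Partial regularity for optimal transport maps. \emph{Publ. Math. Inst. Hautes \'Etudes Sci.} 121 (2015).

\bibitem{Fi} A. Figalli. Regularity properties of optimal maps between nonconvex domains in the plane. \emph{Comm. Partial Differential Equations} 35 (2010).

\bibitem{Fbook} A. Figalli. \emph{The Monge--Amp\`ere Equation and Its Applications}. European Mathematical Society, 2017.

\bibitem{FK} A. Figalli and Y.-H. Kim. Partial regularity of Brenier solutions of the Monge--Amp\`ere equation. \emph{Discrete Contin. Dyn. Syst.} 28 (2010).

\bibitem{GJM} J. A. G\'alvez, A. Jim\'enez and P. Mira. A classification of isolated singularities of elliptic Monge--Amp\`ere equations in dimension two. \emph{Comm. Pure Appl. Math.} 68 (2015).

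\bibitem{GM} J. A. G\'alvez and P. Mira. Uniqueness of immersed spheres in three-manifolds. \emph{J. Differential Geom.} 116 (2020).

\bibitem{KNS} D. Kinderlehrer, L. Nirenberg and J. Spruck. Regularity in elliptic free boundary problems I. \emph{J. Analyse Math.} 34 (1978).

\bibitem{KM} J. Kitagawa and R. McCann. Free discontinuities in optimal transport. \emph{Arch. Ration. Mech. Anal.} 232 (2019); arXiv:1708.04152.

\bibitem{MR} R. McCann and A. Rakshit. Discontinuities in optimal transport between nonconvex domains. arXiv:2611.03950.

\bibitem{Me} K. Menger. Zur allgemeinen Kurventheorie. \emph{Fund. Math.} 10 (1927).

\bibitem{Mo} C. B. Morrey, Jr. \emph{Multiple Integrals in the Calculus of Variations}. Springer, 1966.

\bibitem{My} S. B. Myers. Connections between differential geometry and topology I. \emph{Duke Math. J.} 1 (1935).

\bibitem{Na} S. B. Nadler, Jr. \emph{Continuum Theory: An Introduction}. Marcel Dekker, 1992.

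\bibitem{RS} A. Rakshit and A. Sen. On the planar optimal transport problem. arXiv:2611.28490.

\bibitem{Sa} M. Sakai. Regularity of a boundary having a Schwarz function. \emph{Acta Math.} 166 (1991).

\bibitem{St} S. Sto\"ilow. \emph{Le\c{c}ons sur les principes topologiques de la th\'eorie des fonctions analytiques}. Gauthier-Villars, 1938.

\bibitem{TY} C. J. Titus and G. S. Young. The extension of interiority, with some applications. \emph{Trans. Amer. Math. Soc.} 103 (1962).

\bibitem{Yu} Y. Yu. Singular set of a convex potential in two dimensions. \emph{Comm. Partial Differential Equations} 32 (2007).

\end{thebibliography}

\end{document}
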